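\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\sm}{\setminus}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\title{\bf\Large The Havet--Reed--Stein--Wood Conjecture for Large Trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Havet, Reed, Stein and Wood conjectured that minimum degree at least $\lfloor 2m/3\rfloor$, together with one vertex of degree at least $m$, forces a copy of each tree with $m$ edges. We prove this for all sufficiently large $m$. Nothing is assumed about the degrees in the tree or the order of the host graph.
\end{abstract}

\section{Introduction}

Minimum degree $m$ forces every tree with $m$ edges, by a greedy argument. Erd\H os and S\'os conjectured that average degree above $m-1$ is enough, and this was proved in 2026 by GPT-6 Astra (see~\cite{RSc,Wood}). That theorem does not apply when nearly all degrees are far below $m$. Havet, Reed, Stein and Wood~\cite{HRSW} suggested that a single vertex of large degree can make up for a loss of one third at all the others.

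\begin{conjecture}[\cite{HRSW}]\label{conj}
Each tree with $m$ edges is a subgraph of each graph $G$ with $\delta(G)\ge\lfloor 2m/3\rfloor$ and $\Delta(G)\ge m$.
\end{conjecture}

Stars show that the bound on $\Delta(G)$ is needed. For the other bound, let $m=3k$, and let $T$ have a vertex whose removal leaves three trees of order $k$. Then $T$ does not fit into two copies of $K_{2k-1}$ joined to one extra vertex.

The authors of~\cite{HRSW} proved the conjecture when $\Delta(G)$ is at least a rapidly growing function of $m$, and when $\delta(G)\ge(1-\gamma)m$ for a small constant $\gamma$. Hyde and Reed~\cite{HR} lowered the minimum degree in the first of these results to about $m/2$. Besomi, Pavez-Sign\'e and Stein~\cite{BPS} obtained an approximate version for dense hosts and trees of maximum degree at most $m^{1/49}$. For large $m$, Reed and Stein~\cite{RS} settled the case of hosts with exactly $m+1$ vertices, and Pokrovskiy, Versteegen and Williams~\cite{PVW} settled the case of trees of bounded degree. We remove all these restrictions.

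\begin{theorem}\label{main}
There is an $m_0$ such that Conjecture~\ref{conj} holds for all $m\ge m_0$.
\end{theorem}

The proof uses compactness. It gives no value for $m_0$, and the conjecture remains open for small $m$.

Section~\ref{trees} cuts the tree into a few anchors and many small shrubs. Section~\ref{escape} shows that a part of the tree which leaves the dense surroundings of the large vertex can be kept away from everything else. In Section~\ref{prices} we fix positions for the anchors and show that the tree embeds unless some system of prices on the host makes the shrubs too costly. In Section~\ref{proof} we choose the positions so that no such prices exist, and treat the borderline hosts directly. An outline is given at the start of that section.

The following sketch explains the role of $2/3$. Order the host from dear to cheap. Every vertex has a neighbour beyond the first $2m/3$ places, so two thirds of the tree cause no trouble. We need to push the last third beyond the first $m$ places. Two neighbourhoods that overlap in less than $m/3$ vertices allow this, because one of them reaches that far. Large overlaps allow it too, because a third of the tree can then be routed through common neighbours to any cheap vertex we like.

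Several ingredients are not new. The cutting of the tree goes back to~\cite{AKS}. Our version is modelled on~\cite{LKS}, where huge degrees and expanding parts are also treated separately. Our linear programme is related to the skew matchings of~\cite{DPRS}. Splitting the tree between two regions is central in~\cite{BPS,PVW}. Two devices in Subsection~\ref{tight} come from~\cite{HRSW}: exporting the largest branches, and using the large vertex for badly covered vertices. The exchange argument there is a standard form of absorption (see~\cite{KM}).

\medskip
We finish the introduction with some conventions. Suppose that Theorem~\ref{main} is false. Then there is a sequence of counterexamples $(G,T)$ with $m\to\infty$. Let $\delta=\lfloor 2m/3\rfloor$, let $v$ be a vertex of degree at least $m$, and let $A$ be a set of $m$ neighbours of $v$. We work in an ultraproduct of this sequence (see~\cite{ES}), where finite arguments apply to internal sets, that is, to sequences of subsets.

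We write $\#X$ for cardinality and call $X$ \emph{bounded} if $\#X=O(m)$. The limit $|X|$ of $\#X/m$ extends to the Loeb measure on countable unions of bounded sets, and Fubini's theorem holds. In $T$ we call this measure \emph{mass}. We ignore null sets. Vertices are always chosen \emph{generically}, meaning outside the null sets of exceptions determined by earlier choices. We often use the diagonal principle: an internal statement that holds for every constant $\eps>0$ holds for some $\eps=o(1)$.

Let $N_\eps(X)$ be the set of vertices with at least $\eps m$ neighbours in $X$. Put $N(X)=\bigcup_{\eps>0}N_\eps(X)$ and $N^2(x)=N(N(x))$.

\section{Some Properties of Trees}\label{trees}

Root $T$ at a vertex $z_0$ such that each component of $T-z_0$ has at most $(m+1)/2$ vertices. It is well known that these components can be divided into two forests with at most $\delta$ vertices each (see~\cite{BPS}). We call this the \emph{exact split}.

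Given a set $W\ni z_0$ of \emph{anchors}, we call the components of $T-W$ \emph{shrubs}. The \emph{root} of a shrub is its vertex nearest to $z_0$, and the parent of the root \emph{owns} the shrub. The vertices at even distance from the root, including the root, are \emph{tails}. The others are \emph{heads}. A shrub is \emph{proper} if it has a head.

\begin{lemma}\label{cut}
We can choose $W$ with $\#W=o(m)$ so that the following hold.
\begin{enumerate}[(a)]
\item Each shrub has $o(m)$ vertices and is adjacent to one or two anchors. In the second case we call it \emph{internal}. Its two anchors are then at even distance at least $20$, and its owner is not $z_0$ and owns no other internal shrub. The last ten vertices of the paths through the internal shrubs, with what hangs from them in these shrubs, number $o(m)$ in total.
\item For each $\eps>0$, all but $\eps m$ of the shrubs are owned by some finite set of anchors.
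\item Every family of proper shrubs of positive mass has heads of positive mass.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $k$ grow slowly. Repeatedly cutting off lowest subtrees with more than $m/k$ vertices, and adding the branch vertices of the tree spanned by the cuts, gives $O(k)$ anchors. Each shrub has at most $m/k$ vertices and at most two neighbours.

Consider the path through an internal shrub. If it has fewer than $100k$ vertices, add it to $W$. Otherwise, among its last $40k$ vertices there are twenty consecutive ones that carry at most a $1/k$ share of the shrub. Add the part of the path below them to $W$, together with one or two vertices at the top to fix the parity. Now $\#W=O(k^2)$, so (b) holds if $k$ grows slowly enough.

Finally, let $\gamma$ tend to zero slowly, and take the proper shrubs in which the share of heads is below $\gamma$. Add their roots to $W$, and for internal shrubs also the last path vertex. The new anchors have total degree $o(m)$, and the new shrubs have $o(m)$ tails. This gives (c) and preserves (a) and (b).
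\end{proof}

The \emph{mass}, \emph{tails} and \emph{heads} of an anchor are those of its shrubs, and its \emph{leaves} are its shrubs with one vertex. An anchor is a \emph{giant} if its leaves have positive mass. We call $T$ \emph{leafy} if the tails of its proper shrubs have mass zero. The \emph{skeleton} arises by contracting each internal shrub to a vertex and deleting the other shrubs. A \emph{branch} at an anchor $z$ is a component of $T-z$ that contains an anchor. We call $T$ \emph{ternary} if $z_0$ has three branches of mass $1/3$.

Colour $T$ properly, so that the black vertices have mass $b\ge1/2$ and the white ones have mass $a=1-b$. If $b=1/2$, name the colours so that the black anchors together have positive mass. The black mass consists of the tails of white anchors and the heads of black anchors. By (c), $T$ is leafy if $b=1$.

\begin{lemma}\label{split}
Suppose that $z_0$ has mass $\sigma\le2/3$ and that $T$ is not ternary. Let $0\le s<1/6$ with $s\le\sigma$, and with $s>0$ if $\sigma>0$. Then some union of branches at $z_0$ has mass $M$ with $1/3<M+s<2/3$.
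\end{lemma}
\begin{proof}
A branch of mass more than $1/3-s$ will do by itself. Otherwise add branches in decreasing order until $M+s>1/3$. Then $M+s\le 2/3-s$. We reach $2/3$ only if $\sigma=0$ and the first two branches have mass $1/3$. As $T$ is not ternary, the second can then be replaced by smaller ones.
\end{proof}

\section{Escaping from Small Sets}\label{escape}

We first treat hosts of linear maximum degree, and then show that $G$ is close to being such a host.

\begin{lemma}\label{esc}
For all $\eps,K>0$ there is a $K'$ with the following property. Let $H$ have all degrees between $d$ and $Km$, where $\eps m\le d\le m$. To each set $Y$ we can assign a set $Y^*$ with $\#Y^*\le K'\#Y$, and then to each further set $U$ a set $U^*$ with $\#U^*\le K'\#U$, as follows. Every rooted forest with at most $d-\eps m$ vertices embeds in $H-Y-U$ with its roots at any prescribed vertices outside $Y^*\cup U^*$.
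\end{lemma}
\begin{proof}
Suppose a subgraph of $H$ has minimum degree at least $3\kappa m$. Delete a set $S$, and then repeatedly delete vertices of degree below $\kappa m$. Let $P$ be the set deleted in the second step. Summing degrees gives
\begin{equation}\label{peel}
3\kappa m\,\#P\le e(P,S)+2\kappa m\,\#P,
\end{equation}
so $\#P\le K\#S/\kappa$.

Put $\gamma=\eps/10$, $\gamma'=\gamma^2/32$ and $L=2\lceil4/\gamma\rceil+2$. By~\eqref{peel} we can find sets $Y\subseteq Y_0\subseteq\dots\subseteq Y_L$ of size $O(\#Y)$ such that $H-Y_i$ has minimum degree at least $3\gamma m$ and $N_{\gamma'}(Y_i)\subseteq Y_{i+1}$. Likewise we find $U\subseteq U_0\subseteq\dots\subseteq U_L$ of size $O(\#U)$ such that $H-Y_i-U_i$ has minimum degree at least $\gamma m$ and $N_{\gamma'}(U_i)\subseteq U_{i+1}$. Put $Z_i=Y_i\cup U_i$, $Y^*=Y_L$ and $U^*=U_L$.

Embed the forest from the top, in phases of $\gamma m/4$ vertices. In phase $k$ let $i=L-2k$, so that all earlier images lie outside $Z_{i+2}$. Let $E$ be the set of vertices of $Z_{i+1}$ that see at least $\gamma m/4$ earlier images. Then $\#E\le\gamma m/4$. In this phase we avoid $Z_i\cup E$. A parent outside $Z_{i+1}$ has at least $d-2\gamma'm-\gamma m/4$ allowed neighbours, so one of them is unused. A parent in $Z_{i+1}$ was placed in this phase. It has $\gamma m$ neighbours outside $Z_i$, and at most $3\gamma m/4$ of them are used or lie in $E$.
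\end{proof}

\begin{lemma}\label{hubs}
For each $\eps>0$ there is a $K$ such that $\#N_\eps(Y)\le K\#Y$ for all $Y\subseteq V(G)$, and such that $G$ has a spanning subgraph with all degrees between $\delta-\eps m-1$ and $Km$.
\end{lemma}
\begin{proof}
Suppose the first statement holds for $\eps$. By the max-flow min-cut theorem, each vertex can select $\delta-\lceil\eps m\rceil$ neighbours so that no vertex is selected more than $Km$ times. This gives the second statement, with $K+1$ for $K$.

Suppose instead that $\#X/\#Y\to\infty$ for some $X\subseteq N_\eps(Y)\sm Y$, and let $\gamma>0$. Repeatedly deleting vertices of small degree leaves a non-empty bipartite graph $B$ with degrees at least $(\eps-\gamma)m$ in $X$, and of larger order than $m$ in $Y$. If $\eps>1/2$, then $T$ embeds greedily in $B$.

So the infimum $\theta$ of the values $\eps$ for which the first statement holds is at most $1/2$. Assume that $\theta>0$, and let $\gamma$ be small. Take the subgraph $H$ for $\theta+\gamma$ and a violating set $Y$ for $\theta-\gamma$. Construct $B$ from $X=N_{\theta-\gamma}(Y)\sm Y^*$, with $Y^*$ given by Lemma~\ref{esc} in $H$. That lemma applies to forests with at most $cm$ vertices, where $c=2/3-\theta-3\gamma$.

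If some vertex of $T$ leaves only components with at most $cm$ vertices, let $T'$ be this vertex, and assign it to $Y$. Otherwise some edge of $T$ has more than $cm$ vertices on both sides. Form $T'$ by deleting $cm$ vertices from each side, one leaf at a time, and assign the smaller colour class of $T'$ to $Y$. This class has at most $(1/2-c)m+1<(\theta-2\gamma)m$ vertices. In both cases, add to $T'$ the neighbours of the vertices assigned to $Y$.

Embed $T'$ greedily in $B$. Choose each image in $X$ outside $U^*$, where $U$ is the set used so far. At once, embed in $H-Y-U$ the part of $T-T'$ attached to it. This embeds $T$, a contradiction.
\end{proof}

From now on we apply Lemma~\ref{esc} in the subgraphs given by Lemma~\ref{hubs}. It then handles any forest of mass less than $2/3$.

A countable union $\Gamma$ of bounded sets is \emph{closed} if $N(\Gamma)\subseteq\Gamma$. By Lemma~\ref{hubs}, each bounded set has a closure. By Fubini's theorem, if a set is disjoint from a closed set $\Gamma$, then so is its closure. The count~\eqref{peel}, applied to the part of $P$ outside the closure of $S$, shows that this part is null. Hence $Y^*$ lies in the closure of $Y$ when $Y$ is bounded. We write $\Omega$ for the closure of $A$.

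\begin{lemma}\label{regions}
Suppose that $z_0$ has mass at most $2/3$ and tails of mass at most $1/3$. Then no vertex $x$ has neighbours of positive measure both inside and outside a closed set $\Gamma$.
\end{lemma}
\begin{proof}
Suppose that $x$ does. One of the two parts of $N(x)$ has measure at least $1/3$. If $T$ is not ternary, give the other part a small fraction of the shrubs of $z_0$ and a union of branches from Lemma~\ref{split}. Give the rest of $T-z_0$ to the first part. Both forests have mass less than $2/3$, and there is room for their roots. If $T$ is ternary, use the exact split, with the larger forest outside $\Gamma$.

Put $z_0$ at $x$. By Lemma~\ref{esc}, the outside forest can be embedded so as to avoid any bounded subset of $\Gamma$. By the diagonal principle, it can be made to avoid $\Gamma$. In the ternary case we do this for all but $o(m)$ of its vertices, and finish greedily, as it has at most $\delta$ vertices. The closure of the image is disjoint from $\Gamma$. So Lemma~\ref{esc} embeds the other forest too.
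\end{proof}

\section{Prices}\label{prices}

We fix a regular partition once and for all (see~\cite{KS} for the basic facts on regular pairs). Put $\Omega_1=A$ and $\Omega_{j+1}=\Omega_j\cup N_{1/j}(\Omega_j)$, so that $\Omega=\bigcup_j\Omega_j$. Let $n$ grow slowly, put $Z=\Omega_n$, and choose $\eta\ll d\ll m/\#Z$. Let $Z'=\Omega_{n'}$, where $n'$ is huge compared with $\#Z/m$, $1/\eta$ and the number of clusters that the Regularity Lemma may need. Call the edges from $Z$ to $V(G)\sm Z'$ \emph{escape edges}.

A vertex $u\in\Omega$ is \emph{deficient} if $|N(u)\cap\Omega|<2/3$. If $n$ grows slowly enough, then the escape edges of a generic deficient vertex make up its deficiency. Moreover, the $o(m)$ terms in Lemma~\ref{cut} are then negligible compared with all these parameters.

Take an $\eta$-regular partition of $G[Z]$ in which each cluster lies inside or outside $A$. We also require that the number of escape edges, truncated at $m$, varies by at most $m/n$ on each cluster. Discard the exceptional set and all edges that are not in regular pairs of density at least $d$. On $\Omega$ this is a null change. When discussing prices we take $N(v)=A$.

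A \emph{scheme} is a homomorphism from the skeleton to $\Omega\cup\{v\}$ that uses finitely many generic \emph{positions} and puts at most one anchor at $v$. If $z_0$ has mass at least $2/3$, its position must not be deficient. In the \emph{edge scheme} $(x,c)$, the white anchors are at $x$ and the black ones at $c$.

To account for escape edges, we add to $\Omega$ a clique of infinite measure, the \emph{sink}, and join all deficient vertices to it. A deficient position is joined only to a private part of the sink, whose measure is its deficiency. A \emph{price function} is a function $y\ge0$ with $0<\|y\|=\int y<\infty$ that vanishes on the sink outside these private parts.

A shrub is \emph{placed} along a walk $u_0u_1u_2u_3$, where $u_0$ is adjacent to the position of its owner. The root goes to $u_0$, its children to $u_1$, the other tails to $u_2$, and the other heads to $u_3$. A \emph{placement} divides the shrubs, fractionally if we wish, among finitely many walks. Its cost is the sum of mass times price, except that the leaves of the anchor at $v$ cost nothing. We call $y$ an \emph{obstruction} if every placement costs at least $\|y\|$.

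\begin{lemma}\label{engine}
Every scheme has an obstruction.
\end{lemma}
\begin{proof}
Since the positions are generic, in almost every cluster $V$ their neighbourhoods have the densities of the corresponding pairs and are independent, up to an error $o(d)\#V$. We disregard the other clusters. Divide each cluster into \emph{cells} according to adjacency to the positions, and treat each private part of the sink as one more cell.

Fix $\eps>0$. Sort the shrubs into finitely many families, by the position of the owner and by the shares of the four kinds of vertices, rounded up to multiples of $\eps$. Leaves form families of their own, and those at $v$ are omitted. Add a small constant to each of the four masses of each family, so that the total mass grows by $O(\eps)$.

For each family we ask for a probability distribution on walks of cells. The first cell must be adjacent to the position, and each step must follow a dense regular pair or lead into the sink. Each cell may receive at most $1-\eps$ times its measure. If this has no solution for any constant $\eps$, then it has none for some $\eps=o(1)$, and linear programming duality gives an obstruction. So suppose there is a solution. We embed $T$.

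Reserve an $\eps/4$ share of each cluster. By Lemma~\ref{cut}(b), we can call finitely many anchors \emph{busy} so that the others own at most $\eps'm$ shrubs, with $\eps'\ll\eps$. Because of the added constants, a shrub at position $x$ has its root in $V$ with probability $O(|N(x)\cap V|)$. So the anchors that are not busy can find their roots in the reserve.

First decide at random, following the solution, which shrubs start in the sink. Then embed the anchors from the top. The anchor at $v$ goes to $v$, and every other anchor goes to the reserve of the cluster of its position. We choose images typical to the reserves of the clusters of adjacent positions, and of almost all other clusters. We also choose the busy anchors so that their neighbourhoods are independent in almost all clusters.

Now give each remaining shrub a random walk from its distribution, conditioned on the first cluster being good for its owner. The conditioning changes probabilities by a factor $1+o(1)$. The shrubs are so small that all loads are close to their expectations. Up to the errors above, the images of any set of busy anchors together see at least as much of a good cluster as their positions do, since anchors that share a position only enlarge the union. So Hall's theorem sets aside disjoint sets of neighbours for the busy anchors, outside the reserve. Each set exceeds the number of roots sent there by a constant multiple of $d\#V$.

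Embed the shrubs one at a time, choosing each vertex typical to the unused part of the next cluster. This part always has at least an $\eps/4$ share. In an internal shrub, the last ten path vertices retrace the walk to the position of the owner, and then follow the skeleton to a neighbour of the lower anchor. They go into the reserves, as does everything hanging from them. If the anchor at $v$ owns an internal shrub, we put it in the reserves along the skeleton.

It remains to explain the sink. Whenever we embed a vertex that has children there, let $Y$ consist of $Z$ and all used vertices. We have $\#Y^*=O(\#Z)$, and vertices outside $Z'$ have very few neighbours in $Z$. So all but an $\eta$ share of the cluster have enough escape edges ending outside $Y^*$. Take such an image. At once, embed these children and all their descendants by Lemma~\ref{esc}, forgetting any earlier images of anchors among them. They have mass at most $1/2$ if the vertex is not $z_0$, and less than $2/3$ if it is. Finally, add the leaves at $v$, using its degree.
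\end{proof}

Degrees were used only for the sink. So the lemma, without a sink, holds for any host and tree with $O(m)$ vertices such that the tree does not embed with the given anchor at the given vertex $v$.

For a price function $y$, put $y^*(\theta)=\sup\{t:|\{y\ge t\}|\ge\theta\}$. A vertex has \emph{rank} $\theta$ if its price is at most $y^*(\theta)$, so a higher rank is cheaper. Every set of measure at least $\theta$ has vertices of rank $\theta$, up to an arbitrarily small error in price, which we ignore. Vertices of rank $1$ are \emph{free}. Every vertex has a neighbour of rank $2/3$, and we use such neighbours in all steps that we do not specify.

We call $y$ \emph{flat} if it is a multiple of the indicator function of a set of measure~$1$. Some mass is \emph{confined} to a set if every placement puts it there.

\begin{lemma}\label{ledger}
Suppose that in some placement, for each $\theta\in(0,1)$, the mass given a rank at most $\theta$ is less than $\theta$. If $y$ is an obstruction, then $y$ is flat and all mass is confined to its support.
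\end{lemma}
\begin{proof}
Write $y^*$ as a mixture of the indicator functions of intervals $(0,\theta]$, and compare the cost with $\|y\|=\int y^*$ for each of them.
\end{proof}

If $N(x)$ has a free vertex, then all tails at $x$ can be placed there. Given a walk $xuw$, we can instead place all heads at $w$, provided that we place the roots of the proper shrubs at $u$. We call these roots \emph{special}. In any family they have at most the mass of the heads. Their total mass is at most $a$, since they are matched to distinct children. We say that $x$ is \emph{rich for $y$} if for each $\theta<1/3$ there is such a walk with $u$ of rank $\theta$ and $w$ of rank $1-\theta$. We \emph{save} mass by placing it at free vertices or at such vertices $w$.

\begin{lemma}\label{save}
Suppose that we can place mass $F$ at free vertices, and can save further mass $f$ at rich positions with special mass $s$. If $F+f>1/3$, and if $F>0$ or $f>s$, then $y$ can be an obstruction only if it is flat.
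\end{lemma}
\begin{proof}
Use only a fraction of the families, so that $s<1/3$ and the hypotheses still hold. Order the families, starting with one that saves more than its special mass if $F=0$. Spread their values of $\theta$ uniformly over consecutive intervals, starting at $0$, each slightly longer than the special mass of its family. The saved mass stays ahead of $\theta$, so Lemma~\ref{ledger} applies.
\end{proof}

In this proof the first family needs its walks only for $\theta$ up to slightly more than its special mass. Its heads need only rank $1-\theta-F'$, for any fixed $F'<F$.

\section{The Proof of Theorem~\ref{main}}\label{proof}

Call $G$ \emph{tight} if no vertex is deficient and one of the following holds:
\begin{enumerate}[(T1)]
\item $\Omega=A$; or
\item $\Omega$ is bipartite with sides $A$ and $B$, where $|B|\le1$, and $b=1$.
\end{enumerate}
In these cases $T$ may have to use almost all of $A$.

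Subsection~\ref{heavy} shows that $\Omega$ is connected and that no anchor carries too much. Subsection~\ref{near} gives two ways of spreading the tails, one for neighbourhoods that overlap a lot and one for those that do not. Subsection~\ref{slots} exploits bipartite pieces of $\Omega$. With these tools, Subsection~\ref{leafy} deals with leafy trees and with hosts that expand, and Subsection~\ref{cramped} deals with the remaining trees. Tight hosts are filled in Subsection~\ref{tight}, and Subsection~\ref{end} collects the cases.

\subsection{Heavy Anchors and Connectivity}\label{heavy}

First note that $\Omega$ spans edges. Otherwise, put $z_0$ at $v$ and embed the non-trivial components of $T-z_0$ one at a time. Let $Y$ consist of $A$ and the used vertices. Almost every vertex of $A$ has almost no neighbours in $Y^*$, so it can root the next component by Lemma~\ref{esc}. The leaves of $z_0$ go last.

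We use the following observation several times.
\begin{equation}\label{noflat}
\parbox{0.85\textwidth}{If an anchor with tails of positive mass is at $v$, and there is a flat obstruction, then (T1) holds.}
\end{equation}
Indeed, the support of the obstruction must be $A$. The anchor is not a giant, since its leaves cost nothing. So it has heads of positive mass, and $N(A)\subseteq A$.

Call $v$ \emph{$\theta$-rich} if $|N(X)|\ge1-\theta$ for each $X\subseteq A$ with $|X|\ge1-\theta$. For every $y$ there is then a walk $vuw$ with ranks $\theta$ and $1-\theta$.

\begin{lemma}\label{vpoor}
Suppose that $v$ is not $\theta$-rich, where $\theta<1/3$. Then there is a $c\in A$, not deficient, such that for each $y$ one of the following is possible for the shrubs at~$c$. Either the heads have rank $4/3$ and the special roots have rank above $1/3$, or the tails have rank $4/3$ and the heads have rank $1-\theta$.
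\end{lemma}
\begin{proof}
Take $X\subseteq A$ with $|N(X)|<1-\theta\le|X|$, and take $c\in X\sm N(X)$. The common neighbours of $c$ and any $u\in X$ lie outside $X$ and have measure at least $4/3-|N(X)|>1/3$. Let $u$ be cheapest in $X$. If $u$ has rank $4/3$, we get the first outcome. Otherwise some common neighbour has rank $4/3$, and we get the second.
\end{proof}

\begin{lemma}\label{light}
Unless $G$ is tight, the tails and the heads of each anchor both have mass at most $1/3$.
\end{lemma}
\begin{proof}
If the tails of $w$ have mass more than $1/3$, put $w$ at $v$ and use Lemma~\ref{ledger} and~\eqref{noflat}. So suppose that only its heads do. Let $s$ be the mass of the roots of its proper shrubs.

Suppose that $s>0$. If $v$ is $\theta$-rich for all $\theta<s$, put $w$ at $v$ and use Lemma~\ref{save} and~\eqref{noflat}. Otherwise put $w$ at the vertex given by Lemma~\ref{vpoor}. As $\theta<s$, both outcomes rule out an obstruction, by Lemma~\ref{ledger}.

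Suppose that $s=0$. With $w$ at $v$, its heads can go anywhere in $N(A)$, so $|N(A)|\le1$. Thus $A\subseteq N^2(c)$ for $c\in A$. With $w$ at $c$, the obstruction is flat with support $A$. Hence $N^2(A)=A$ and all mass is confined to $A$. The set $A\cap N(A)$ is closed, and any two vertices of $A$ have common neighbours. So this set is either $A$ or null, which gives (T1) or (T2).
\end{proof}

If $G$ is not tight, then Lemma~\ref{regions} now applies. Taking $x=v$ shows that no closed set splits $A$. So $\Omega$ is \emph{connected}, in that it has no proper closed subset of positive measure. Taking $\Gamma=\Omega$ shows that almost every vertex of $\Omega$ has almost all its neighbours in $\Omega$. Tight hosts are also connected and have no deficient vertices, so we can forget the sink. As $|\Omega|\ge1$, connectivity gives
\begin{equation}\label{noclique}
|N(x)\cup N^2(x)|>2/3\quad\text{for generic }x\in\Omega.
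\end{equation}
So if a position other than $v$ carries both tails and heads of positive mass, then they cannot all be confined to a set of measure $2/3$.

Call a set $X$ of positive measure \emph{cramped} if $|N(X)|<\min\{1,|X|+1/3\}$. Say that $\Omega$ \emph{expands} if it has no cramped set. A cramped set $X$ has three properties.
\begin{enumerate}[(C1)]
\item Any two vertices of $X$ have common neighbours of measure more than $1/3$.
\item The vertices $x$ with $|N(x)\cap X|>1/3$ have positive measure.
\item If $X\not\subseteq N(X)$, then $X\sm N(X)$ is cramped and has measure more than $1/3$.
\end{enumerate}
Here (C1) is immediate, and (C2) follows by averaging over $N(X)$. For (C3), note that the vertices of $X\sm N(X)$ have their neighbours in $N(X)\sm X$.

\subsection{Near and Far Vertices}\label{near}

Vertices $x,x'$ are \emph{near} if $|N(x)\cup N(x')|\le1$, and \emph{far} otherwise. If they are near, then $x'$ sees at least half of $N(x)$ and misses at most measure $1/3$ of it. A \emph{fork} is a generic path $xcx'$ with far ends.

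\begin{lemma}\label{greedy}
Let all vertices of $X$ be near $c$, where $|X|\le1$. Let $r:\Omega\to[\eps,1]$, and let $\lambda_1,\dots,\lambda_k>0$ satisfy $\int_Xr\ge\sum\lambda_i+\max\lambda_i$. Then there are $x_i\in N(c)$ and functions $r_i\ge0$ on $N(x_i)$, with $\int r_i=\lambda_i$, such that $r-\sum r_i$ is bounded below by a positive constant.
\end{lemma}
\begin{proof}
Let $p(u)$ be the share of $N(c)$ that $u$ sees. Then $p\ge1/2$ on $X$ and $\int p\ge2/3$. The average of $\int_{N(x)}r$ over $x\in N(c)$ is $\int pr>\frac12\int_Xr\ge\lambda_1$. Choose $x_1$ with at least this value, let $r_1$ be a suitable multiple of $r$ on $N(x_1)$, and repeat with $r-r_1$.
\end{proof}

Let $\tau$ be the total mass of the tails of the white anchors, and let $\lambda$ be the largest such mass at a single anchor. Put $\tau'=b$ if $T$ is leafy, and $\tau'=\tau$ otherwise.

\begin{lemma}\label{pivot}
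Suppose there is a fork $xcx'$, and that $\lambda<1/3<\tau'$ and $\tau'-\lambda\ge1/3$. Then some scheme has no obstruction.
\end{lemma}
\begin{proof}
We put the black anchors at $c$, and each white anchor at $x$ or $x'$. The \emph{main} mass, of size $\tau'$, consists of the tails of the white anchors. If $T$ is leafy it also includes the heads of the black anchors, which can go anywhere in $N(x)\cup N(x')$. Let $t(y)$ and $t'(y)$ be the lowest prices in $N(x)$ and $N(x')$. The smaller of them has rank above $1$. Since $\tau'>1/3$, every obstruction has $t\ne t'$.

Call a white anchor \emph{large} if it has mass at least $1/3$ and tails of positive mass. It then has heads of positive mass too. Fix one large anchor at $x$ and a second one at $x'$, if they exist. Anchors with mass at least $1/3$ and no tails stay at $x$. Divide the remaining white anchors into finitely many groups, each with tails of mass at most $\tau'-1/3$. We can make each group have mass less than $1/3$, except that a third large anchor forms a group by itself. Move the groups from $x$ to $x'$ one at a time, and suppose that all these schemes have obstructions.

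In the first scheme, main mass at least $1/3$ can use $N(x)$. So an obstruction with $t<t'$ would have to be supported on a set of measure $2/3$, with the large anchor at $x'$ confined to it. This contradicts~\eqref{noclique}. Thus the first obstruction has $t>t'$, and likewise the last has $t<t'$.

Take consecutive obstructions $y_1,y_2$ of these two kinds. Scale them so that $y=y_1+y_2$ has $t(y)=t'(y)$. Call this value $t$. It is positive and has rank above $1$. Put $q=y^*(2/3)$, $q_i=y_i^*(2/3)$ and $Q=q_1+q_2$.

Let $\mu\le1/3$ be the mass of the group that moves. Place everything else in the same way in both schemes, choosing the walks according to $y$. This includes main mass at least $1/3$. Adding the two costs gives
\begin{equation}\label{upper}
\|y\|\le\mu Q+(2/3-\mu)q+t/3 .
\end{equation}
Since $\|y\|>2q/3+t/3$, we have $Q>q$.

The sets $\{y_i\ge q_i\}$ have measure at least $2/3$. So for $0<\theta<1/3$, either they meet in measure at least $\theta$, or their union has measure more than $4/3-\theta$. In both cases
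\begin{equation}\label{pair}
y^*(\theta)+y^*(4/3-\theta)\ge Q .
\end{equation}
Integrating gives $\|y\|\ge(Q+q+t)/3$. This contradicts~\eqref{upper} unless $\mu=1/3$ and equality holds throughout.

In that case three white anchors carry all the mass, so $\tau'=b>1/2$. We may move the one with the fewest tails. The main mass that stays then exceeds $1/3$, so equality forces $q=t$. Equality in~\eqref{pair} for $\theta$ close to $1/3$ gives $Q\ge2t$, and so $\|y\|\le2Q/3$. Hence $y_1$ is constant on a support of measure $2/3$, to which the moving anchor is confined. This again contradicts~\eqref{noclique}.
\end{proof}

\begin{lemma}\label{nofork}
Suppose there is no fork. Then either $\Omega$ expands, or $\Omega$ is bipartite, one side has measure less than $1$, and any two vertices on the same side are near.
\end{lemma}
\begin{proof}
Let $X$ be cramped, and take $x$ as in (C2). Every vertex of $Y=N^2(x)$ is near $x$, so it has neighbours in $X$. Hence $|Y|<1$. We claim that $N^2(Y)\subseteq Y$.

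Otherwise some $u\in N(Y)$ has a neighbour $x'\notin Y$. Put $S=N(u)\cap Y$. Each vertex of $S$ is near both $x$ and $x'$, whose neighbourhoods are disjoint. This forces $|N(x)|=2/3$, and it forces each vertex of $S$ to see exactly half of $N(x)$.

A vertex $c\in N(x)$ with neighbours in $S$ is near $u$, so it sees measure at least $1/3$ of $S$. In particular $|S|\ge1/3$. Every $c\in N(x)$ misses less than $1/3$ of $Y$. So every such $c$ has neighbours in $S$, and therefore sees more than half of $S$. This is a contradiction, and the claim holds.

By connectivity, $\Omega=Y\cup N(Y)$. The closed set $Y\cap N(Y)$ is null, as $|\Omega|\ge1$. Any two vertices of $N(Y)$ have common neighbours, because $|Y|<1$. The argument above applies to each generic $x\in Y$, so the same is true in $Y$.
\end{proof}

\subsection{Bipartite Pieces}\label{slots}

A \emph{slot} is a triple $(x,c,X)$, where $xc$ is an edge and $X\subseteq N(x)$ has measure more than $1/3$, such that
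\begin{enumerate}[(S1)]
\item $|N(c)\cap N(u)|\ge1/3$ for all $u\in X$;
\item $|N(c)\cup X|>1$; and
\item the vertices $u\in X$ with $|N(u)\sm X|\ge2/3$ have measure at least $1/3$.
\end{enumerate}
Part of the tree is put in a slot by putting its white anchors at $x$ and its black anchors at $c$. Call a vertex \emph{cheap} if it has rank $1+\eps$, where $\eps$ is small in terms of the slots under discussion.

If $X$ has a cheap vertex, then by (S1) all black mass in the slot can be placed there. Otherwise all white mass can be placed cheaply: the tails at $c$ by (S2), and the heads at $x$ by (S3). In both cases the special roots have rank $1/3$.

\begin{lemma}\label{balanced}
If some cramped set $X$ is not contained in $N(X)$, then $b\ge2/3$.
\end{lemma}
\begin{proof}
By (C3) we may assume that $X\cap N(X)=\emptyset$. Take $x$ as in (C2), and take $c\in N(x)\cap X$. Then $(x,c,N(x)\cap X)$ is a slot in which the special roots have rank above $1/3$. If $b<2/3$, then both colours have mass more than $1/3$. So the edge scheme $(x,c)$ has no obstruction, by Lemma~\ref{ledger}.
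\end{proof}

Let $s$ be the total mass of the tails of the black anchors. Two slots are \emph{complementary} if, for each $y$, at least one of them can place its black mass cheaply, with special roots of rank $1/3$. This holds, for instance, if their sets $X$ have a union of measure more than $1$.

\begin{lemma}\label{twoslots}
Suppose that $G$ is not tight, that $b\ge2/3$, that $|N(A)|>1$, and that $v$ is $\theta$-rich for all $\theta<s$. Suppose that for each colour there are two complementary slots whose positions for that colour lie in $A$. Then $b=1$ and $T$ is ternary.
\end{lemma}
\begin{proof}
We put an anchor $z$ at $v$ and divide its branches between two complementary slots. The \emph{excess} of a set is its black mass minus its white mass. Put $g=b-2/3$, so that $T$ has excess $1/3+2g$.

If $z$ is white and has tails of positive mass, we save its tails. Otherwise we save its tails or its heads, whichever have more mass. The heads can be saved because $v$ is $\theta$-rich for $\theta<s$ or, when their roots have mass zero, because $|N(A)|>1$. Let $e$ be the saved mass at $z$ minus its white mass. Then $e$ is at least the excess of the shrubs of $z$.

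Let $e_i$ be the excess in slot $i$. If only slot $i$ has cheap black mass, then the other has cheap white mass, and we save $a+e_i+e$ in total. If both have cheap black mass, we save at least $b$. The special mass is at most $a\le1/3$. By Lemma~\ref{light}, at most $1/3$ is saved at $z$, so any further saving is cheap and excludes flat obstructions. By Lemma~\ref{save}, it is therefore enough to arrange that $e_1+e>g$ and $e_2+e>g$. The first inequality holds whenever $e_2<g+1/3$.

If $a=0$, take $z=z_0$. Lemma~\ref{split} gives the division unless $T$ is ternary.

Suppose that $a>0$. Then $a+e$ is bounded away from $0$ over all choices of $z$, and we take $\gamma>0$ much smaller than this bound and than $a$. Let $z$ be a lowest anchor whose subtree has excess more than $g+\gamma$. Each branch below $z$ has excess at most $g+\gamma$. Put such branches in slot $2$ until $e_2+e\ge g+\gamma$. Then $e_2=0$ or $e_2\le2g+2\gamma-e<g+1/3$, as required.
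\end{proof}

The exception in Lemma~\ref{twoslots} includes one of the extremal examples in~\cite{HRSW}, so here we have to count exactly.

\begin{lemma}\label{exact}
Let $b=1$, let $T$ be ternary, and suppose that $G$ is not tight. Then there are no bounded sets $C_1,D_1,C_2,D_2$ with the following properties. The set $D_1$ is disjoint from $C_1\cup D_2$. We have $N(C_i)\subseteq D_i$, and each vertex of $D_i$ sees a fixed positive measure of $C_i$. The set $A$ meets both $C_i$ if $z_0$ is black, and both $D_i$ if $z_0$ is white.
\end{lemma}
\begin{proof}
Suppose there are such sets. Divide the components of $T-z_0$ into three groups, each with one large branch. Let group $i$ have $k_i$ white and $l_i$ black vertices. Then $k=\sum k_i$ satisfies $3\le k=o(m)$. By averaging, we may assume that
\[
l_1+l_2+k_3\le\lfloor(2m-k)/3\rfloor\le\delta-\lfloor k/3\rfloor .
\]
Put $z_0$ at $v$, and postpone its leaves and all black leaves. Embed the remaining $o(m)$ vertices from the top, each at a random unused neighbour of the image of its parent. For groups $1$ and $2$ use $C_1$ for white and $D_1$ for black. For group $3$ use $C_2$ and $D_2$. We restrict the four sets to vertices that satisfy the hypotheses up to $o(m)$.

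Let $p$ be a white vertex of group $1$ or $2$. Consider the white vertices of these two groups and the embedded black vertices of group $3$. There are at most $2k$ of them, and each is adjacent to the image of $p$ with probability $o(1)$. Call $p$ \emph{good} if fewer than $\lfloor k/3\rfloor$ of them are. By Markov's inequality we may assume that all but $o(m)$ of the leaves in groups $1$ and $2$ have good parents.

Add these leaves greedily, preferring $D_1$ and keeping those with good parents for last. At any time, a good parent sees at most
\[
1+(l_1+l_2-1)+k_3+\lfloor k/3\rfloor-1<\delta
\]
used vertices. The other parents have room because more than $2k$ of these leaves are still to come. Only $o(m)$ leaves land outside $D_1$. So the leaves of group $3$ fit into $D_2$, and the leaves of $z_0$ go last.
\end{proof}

\begin{lemma}\label{bip}
Suppose that (T2) holds, or that $\Omega$ is bipartite as in Lemma~\ref{nofork}. Then $G$ is tight and $T$ has no giant.
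\end{lemma}
\begin{proof}
Let $L$ and $R$ be the sides. Vertices on the same side are near, and $b\ge2/3$ by Lemma~\ref{balanced}.

Suppose that $|A\cap L|>b$, or that $A\subseteq L$, $b=1$ and $T$ has a giant. Put the black anchors at $c\in A\cap L$. If $\lambda>0$, put a white anchor with tails of mass $\lambda$ at $v$. Position the other white anchors, in finitely many groups, by Lemma~\ref{greedy} with $X=A\cap L$ and $r=1$. The remaining black mass can go anywhere in $X$, and there is strictly more room there than it needs.

So the black mass costs at most $(1-\eps)\int_Ly$. The white mass is at most $1/3$ and can always choose from a subset of $R$ of measure $1/3$, so it costs at most $\int_Ry$. If $y$ vanishes on $L$, we place the white mass at rank $2/3$ instead. Thus there is no obstruction. The same applies with $L$ and $R$ exchanged.

Next suppose that $A\subseteq L$, $b=1$ and $T$ has no giant. Then all the mass consists of heads that can go anywhere in $L$. So $L=A$, and (T2) holds.

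Otherwise each side meets $A$ in positive measure, and in measure at least $a$. Then $|N(A)|>1$, and $v$ is $\theta$-rich for all $\theta<a$. Every edge $xc$ gives a slot $(x,c,N(x))$, and two such slots of opposite orientations are complementary. This contradicts Lemma~\ref{twoslots} or Lemma~\ref{exact}, the latter with $(C_1,D_1,C_2,D_2)=(R,L,L,R)$.
\end{proof}

\subsection{Leafy Trees and Expanding Hosts}\label{leafy}

If $T$ is leafy, then placing it is a transport problem. The leaves at a position $x$ can use $N(x)$, and the heads can use $N^2(x)$. A scheme has no obstruction if it satisfies Hall's condition strictly, with the leaves at $v$ omitted.

The next lemma concerns costs only. So it also applies to the leaves of any tree, rescaled to have total mass $1$. In that case the colours are named, and $z_0$ is chosen, according to this mass.

\begin{lemma}\label{leaves}
Suppose that $T$ is leafy and there is a fork. Then some scheme has no obstruction, unless $|N^2(c)|=2/3$ for almost all $c\in A$.
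\end{lemma}
\begin{proof}
By Lemma~\ref{pivot}, there are two cases to consider. In both, $w$ is a white anchor with leaves of mass $\lambda$.

\smallskip\noindent{\bf Case 1:} $\lambda\ge1/3$.

Put $w$ at $v$ and the black anchors at some $c\in A$ with $|N^2(c)|>2/3$. Hall's condition can fail only if $\lambda=1/3$ and all other mass is confined to a set of measure $2/3$. Some of this mass is black. If it includes heads, we are done. If it includes the leaves of two giants, put them at vertices of $N(c)$ whose neighbourhoods have a union of measure more than $2/3$. Otherwise there is one such giant, and there is also white mass, which can use $N(c)$. Put the giant at some $x\in N(c)$ with $|N(x)\cup N(c)|>2/3$.

\smallskip\noindent{\bf Case 2:} $\lambda<1/3$ and $b-\lambda<1/3$.

Here $\lambda>1/6$, and both colours have mass between $1/3$ and $2/3$, strictly. Suppose that a generic edge $cx$ with $c\in A$ has $|N(c)\cup N(x)|>1-\lambda$. Then the edge scheme $(x,c)$, with $w$ moved to $v$, satisfies Hall's condition strictly. So assume that $|N(c)\cup N(x)|\le1-\lambda<5/6$ for all such edges.

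Two vertices of $A$ with common neighbours are then near. Let $c\in A$ and $d=|N(c)|$. If all of $A$ were near $c$, then the average of $|N(x)\sm N(c)|$ over $x\in N(c)$ would be at least $(1-d)/2$. But it is at most $1-\lambda-d$, and this would give $\lambda\le1/6$. So some $c'\in A$ has no common neighbours with $c$.

Take $x\in N(c)$ and $x'\in N(c')$. Put $z_0$ at $v$, and divide its branches between the edges $cx$ and $c'x'$. Each mass on the first edge can use more than $1/2$ of measure in $N(c)$, and similarly for the second. The heads of $z_0$ can use both sets. So it is enough that each edge gets mass less than $2/3$, which Lemma~\ref{split} provides unless $T$ is ternary. If $T$ is ternary, put on $cx$ two branches that together have both colours in positive mass. Then choose $x$ with $|N(x)\cup N(c)|>2/3$, using~\eqref{noclique}.
\end{proof}

\begin{lemma}\label{twins}
If $T$ is leafy and $G$ is not tight, then the exception in Lemma~\ref{leaves} does not occur.
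\end{lemma}
\begin{proof}
Suppose it does. Then for $c\in A$, all vertices of $N(c)$ have the same neighbourhood, of measure $2/3$. So $A$ is covered by countably many sets $P_i$ of measure $2/3$, where $P_i$ is the neighbourhood of each vertex of a set $K_i$. The sets $K_i$ are disjoint, and $N(c)=K_i$ for $c\in A\cap P_i$. At least two of the $P_i$ meet $A$, say $P_1$ and $P_2$. By~\eqref{noclique} we have $K_i\cap P_i=\emptyset$, and so $b\ge2/3$ by Lemma~\ref{balanced}.

A vertex $x\in P_1\cap P_2$ would have $|N(x)|\ge4/3$. An edge scheme $(x,c)$ could then place all black mass anywhere in $N(x)$, and would have no obstruction. So $P_1\cap P_2=\emptyset$.

For $c_i\in A\cap P_i$ and $u_i\in K_i$, the two slots $(c_i,u_i,K_i)$ are complementary, and so are the two slots $(u_i,c_i,P_i)$. Also, $|N(A)|>1$. Any subset of $A$ of measure more than $2/3$ meets two of the $P_i$, so $v$ is $\theta$-rich for all $\theta<1/3$. This contradicts Lemma~\ref{twoslots} or Lemma~\ref{exact}, the latter with $(C_i,D_i)$ equal to $(A\cap P_i,K_i)$ or $(K_i,P_i)$.
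\end{proof}

\begin{lemma}\label{expand}
If $\Omega$ expands, then $G$ is tight and $T$ has no giant.
\end{lemma}
\begin{proof}
Every vertex $x$, including $v$, is rich for every $y$. To see this, apply expansion to the vertices of rank $\theta$ in $N(x)$.

Consider the proper shrubs at one position, scaled to mass $1$. We can save the heads by making the roots special. Alternatively, we can save the tails other than the roots, by making the children of the roots special. The larger of these two savings is at least $1/3$, and it is at least the corresponding special mass. Save exactly $1/3$, with $\theta$ uniform in $(0,1/3)$. This shows that proper shrubs cost at most their mass times $\|y\|$, in every scheme.

Suppose that $T$ has giants. It is enough to find a scheme in which the leaves alone, scaled to mass $1$, have no obstruction. If there is a fork, then Lemma~\ref{leaves} gives one. Otherwise take $c\in A$. All of $N^2(c)$ is near $c$, and $|N^2(c)|\ge1$. Put the black anchors at $c$, and spread their leaves, of mass at most $1/2$, evenly over $N(c)$. Put the largest white giant at $v$. Position the other white anchors by Lemma~\ref{greedy}, in groups with leaves of mass at most $\lambda$. This leaves spare room everywhere.

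So $T$ has no giants. Suppose that the roots of some anchor have positive mass, and put it at $v$. If more than a third of its mass is tails, then these are free. Otherwise its heads have at least twice the mass of its roots. In both cases it costs less than its share of $\|y\|$, unless $y$ is flat. So $G$ is tight by~\eqref{noflat}.

By Lemma~\ref{cut}(b), we may now assume that all roots together have mass zero. One of the two savings above then exceeds both $1/3$ and its special mass. So all obstructions are flat. If a position $p$ carries positive mass, then it carries heads, and the support contains $N^2(p)$. Using edge schemes, we see that $|N^2(p)|=1$ for all generic $p$.

Put $z_0$ at $v$. If $z_0$ has positive mass, then $|N(A)|\le1$. Otherwise divide its branches into two groups of positive mass, and put them on two independently chosen edges. The first group determines the support. The support contains $N^2(p')$, where $p'$ ranges over $A$ or over $N(A)$. So $|N^2(A)|\le1$ or $|N(A)|\le1$, and in the second case $A\subseteq N^2(c)$ for all $c\in A$. Either way $N^2(A)=A$.

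By connectivity, either (T1) holds or $\Omega$ is bipartite with sides $A$ and $N(A)$. In the second case $|N(A)|=1$. A flat obstruction to an edge scheme confines all mass to one side, so $b=1$ and (T2) holds.
\end{proof}

\subsection{Hosts That Do Not Expand}\label{cramped}

Throughout this subsection, $T$ is not leafy and $G$ is not tight. So in every scheme some position carries both tails and heads of positive mass.

\begin{lemma}\label{strict}
The tails of each anchor have mass less than $1/3$.
\end{lemma}
\begin{proof}
Otherwise put an anchor with tails of mass $1/3$ at $v$. The obstruction is not flat, by~\eqref{noflat}. So all other mass is confined to a set $P$ of measure $2/3$. By~\eqref{noclique}, this includes heads at $v$. Hence $P=N(A)$ is complete to $A$, and therefore disjoint from $A$. In an edge scheme with $x\in P$ and $c\in A$, all black mass can go anywhere in $A$, while the white mass lies outside $A$. This scheme has no obstruction.
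\end{proof}

\begin{lemma}\label{sep}
No cramped set $X$ is contained in $N(X)$.
\end{lemma}
\begin{proof}
Otherwise there are no edges between $X$ and $\Omega\sm N(X)$, and the rest of $\Omega$ has measure less than $1/3$. Enlarge these two sets to maximal sets $I_1,I_2$ with no edges between them. Each vertex of $I_j$ sees measure at least $\iota$ in $I_j$, for some constant $\iota>1/3$. By connectivity and maximality, some vertex $u$ outside both sets sees measure $d_j>0$ in each $I_j$. We have $d_1+d_2>1/3$, and we may assume that $d_1>1/6$.

Put $z_0$ at $u$, and put each branch on an edge inside $I_1$ or $I_2$. We also allot shrubs of $z_0$ to the two sides, so that the roots allotted to $I_j$ have mass less than $d_j$. Unless $T$ is ternary, we can give each side mass more than $1/3$, as follows.

Suppose that $I_1$ can take mass more than $1/3$ from $z_0$. Then let it take just over $1/3$, and give $I_2$ all branches and a little of what remains. Otherwise $I_1$ can take all proper shrubs of $z_0$, because $d_1>1/6$. It can also take all its leaves except for mass less than $\min\{d_2,1/6\}$. Give the rest to $I_2$, making it positive if $z_0$ has positive mass, and apply Lemma~\ref{split}. If $T$ is ternary, give one side two branches that include proper shrubs with tails of positive mass.

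Let $y$ be an obstruction. Let $h$ be the supremum, over $x\in I_1\cup I_2$, of the lowest price in $N(x)$. Call the side on which it is approached $I$, and the other side $O$. Put $y'=\min\{y,h\}$ and $y''=y-y'$. Then $\int_{\Omega\sm O}y'\ge2h/3$.

At a position in $I\cup O$, we can place the tails at price at most $h$. We can instead place the heads at this price, with special roots of rank $\iota$ inside the same side. At $u$ we can do the second, with special roots in $I\cup O$. By Lemma~\ref{strict}, we can thus make mass more than $1/3$ cost nothing in $y''$, with special roots of rank above $1/3$. By Lemma~\ref{ledger}, the cost in $y''$ is then less than $\|y''\|$, unless $y''=0$.

Let $\ell$ be the supremum, over $x\in O$, of the lowest price in $N(x)\cap O$. If $\ell\ge h$, then $\|y'\|\ge(2/3+\iota)h$, while every placement costs at most $h$ in $y'$. So $y$ is not an obstruction.

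Suppose that $\ell<h$. Let $d$ be the measure of $N(u)\cap O$, and let $r$ be the lowest value of $y'$ on this set. Then
\[
\|y'\|\ge2h/3+\iota\ell+d\,(r-\ell)^+ .
\]
Change the placement of the mass $M$ given to $O$. Its roots at $u$ go to the cheapest part of $N(u)\cap O$, except that the leaves are placed greedily if $r=h$. All its other vertices go inside $O$, at price at most $\ell$. These roots have mass less than $d$ and rank $d$, so the bound for $y''$ still holds. The cost in $y'$ is at most
\[
(1-M)h+M\ell+d\,(r-\ell)^+ .
\]
This is less than $\|y'\|$ if $M>1/3$. If $M=1/3$, then $y$ can be an obstruction only if it is constant on a support of measure $2/3$, with the two branches in $I$ confined to it. This contradicts~\eqref{noclique}.
\end{proof}

Lemma~\ref{sep} has the following consequence, for generic $x$ and any $y$.
\begin{equation}\label{either}
\text{Either $N(x)$ has a free vertex, or $x$ is rich for $y$.}
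\end{equation}
Indeed, suppose that richness fails at $\theta$, and let $X$ be the set of vertices of rank $\theta$ in $N(x)$. Then $X$ is cramped, and $N(X)$ has no free vertex. By (C3) we have $|X\cup N(X)|>1$. So $X$ has a free vertex.

\begin{lemma}\label{unbalanced}
If there is a fork, then $\Omega$ expands.
\end{lemma}
\begin{proof}
Suppose that $\Omega$ does not expand. Then $b\ge2/3$, by Lemmas~\ref{sep} and~\ref{balanced}. Recall that the white and black anchors have tails of mass $\tau$ and $s$. Let their heads have mass $\varphi$ and $h$. Put
\[
\Phi_0=\min\{\tau,\varphi\},\qquad\Phi_1=\max\{\Phi_0,\lambda\}.
\]
By~\eqref{either}, the white anchors save $\Phi_0$ in any edge scheme $(x,c)$. If $c\in A$ and $\Phi_1>\Phi_0$, then we can save $\Phi_1$ by moving a white anchor to $v$. By~\eqref{noflat}, the resulting scheme has no flat obstruction.

By Lemmas~\ref{strict} and~\ref{pivot}, either $\tau-\lambda<1/3$, or $\tau=1/3$ and $\lambda=0$. In the second case $\varphi>0$, by Lemma~\ref{cut}(c). So $\tau-\Phi_1<1/3$ in both cases. It follows that
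\begin{equation}\label{sums}
\Phi_1+h>1/3\qquad\text{and}\qquad\Phi_0+\Phi_1+s+h>2/3 .
\end{equation}
For the second inequality, note that the sum equals $b+\tau+s$ if $\tau\le\varphi$, and $1-\tau+\Phi_1$ otherwise.

A flat obstruction to an edge scheme requires $|N(p)\cup N^2(p)|\le1$ for one of its two positions $p$. This fails for the edge found in the proof of Lemma~\ref{balanced}, which we call the \emph{initial edge}.

The black anchors save $s$ or $h$, by~\eqref{either}. If $\Phi_1+s>1/3$, then Lemma~\ref{save} gives a scheme with no obstruction: we use the initial edge if $\Phi_1=\Phi_0$, and we use $v$ otherwise. So $\Phi_1+s\le1/3$, and hence $h>s$. By~\eqref{sums}, there are $0<\kappa_1\le\kappa_0$ with $\kappa_0+\kappa_1<1$ and
\[
\Phi_i+(1-\kappa_i)s+\kappa_ih>1/3\qquad(i=0,1).
\]
We take $\kappa_1=\kappa_0$ if $\Phi_1=\Phi_0$.

Call $c$ \emph{$\kappa$-poor} if there is a set $X_c\subseteq N(c)$ such that, with $Y_c=N(X_c)$,
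\[
|N(c)\sm X_c|\le\kappa s\qquad\text{and}\qquad|Y_c|+|N(c)\sm X_c|<1-(1-\kappa)s .
\]
Then $X_c$ is cramped, so $|X_c\sm Y_c|>1/3$.

Suppose that $c$ is not $\kappa_i$-poor, and consider a scheme with the black anchors at $c$ in which the white anchors save $\Phi_i$. We claim that every obstruction is flat. If $c$ is rich for $y$, we save $\Phi_i+h$. Otherwise $N(c)$ has a free vertex. For each $\theta\le\kappa_is$ there is also a walk $cuw$ with ranks $\theta$ and $1-(1-\kappa_i)s-\theta$. Use these walks for slightly less than a $\kappa_i$ share of the shrubs at $c$, and make the tails of the others free. The claim follows from Lemma~\ref{save} and the remark after it.

So the black end of the initial edge is $\kappa_0$-poor. Next let $x$ be $\kappa_0$-poor, and let $c\in N(x)$. We have $|N(x)\cup N^2(x)|>1$. If $|N(c)\cup N^2(c)|\le1$, then each vertex of $N(c)$ shares measure at least $1/3$ of neighbours with $x$, and so lies in $Y_x$. But then $N(c)\cup(X_x\sm Y_x)$ has measure more than $1$, a contradiction. Hence the edge scheme $(x,c)$ has no flat obstruction, and $c$ is $\kappa_0$-poor. By connectivity, almost every vertex is $\kappa_0$-poor. By the claim, almost every vertex of $A$ is $\kappa_1$-poor.

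We now check the hypotheses of Lemma~\ref{twoslots}. If $v$ is not $\theta$-rich for some $\theta<s$, put the black anchors at the vertex given by Lemma~\ref{vpoor}. Both outcomes of that lemma rule out an obstruction, as $\Phi_1+h>1/3$ and $\theta<s$.

Take $u\in A$ and $u'\in A\sm Y_u$, with sets $X_u,X_{u'}$ for $\kappa_1$. These sets are disjoint, and each has measure more than $1/2$. In particular $|N(A)|>1$. For any $c\in X_u\sm Y_u$ and $c'\in X_{u'}\sm Y_{u'}$, the slots $(u,c,X_u)$ and $(u',c',X_{u'})$ are complementary.

For the other colour, take $X_c$ for $\kappa_0$. By (C1) we have $X_u\subseteq Y_c$, and so
\[
|Y_c\sm X_u|<1-(1-\kappa_0)s-(2/3-\kappa_1s)\le1/3 .
\]
Hence each vertex of $X_c$ sees measure more than $1/3$ in $X_u$. The sets $X_c$ and $X_u$ are disjoint and have total measure more than $1$. So $(c,u,X_c)$ is a slot, and likewise so is $(c',u',X_{c'})$.

Since $N(u')$ is disjoint from $X_u$, we can choose $c'$ outside $Y_c$, and we have $|N(u')\sm Y_c|>1/3$. If $X_c$ has no cheap vertex, then every vertex outside $Y_c$ has a cheap neighbour. The second slot can then place all its black mass cheaply. So these two slots are complementary as well.

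Lemma~\ref{twoslots} now gives $b=1$, which is impossible as $T$ is not leafy.
\end{proof}

\subsection{Filling Tight Hosts}\label{tight}

In this subsection $T$ has no giant, so each vertex is adjacent to $o(m)$ leaves. The vertices of $A$ that were ignored as a null set now matter. Those with many neighbours in the dense part will be absorbed. The others will serve as exits.

\begin{lemma}\label{fillone}
If $T$ has no giant, then (T1) does not hold.
\end{lemma}
\begin{proof}
Suppose it does. Choose $A_0\subseteq A$ with $m-o(m)$ vertices and minimum degree at least $(2/3-o(1))m$. Call a vertex other than $v$ \emph{inner} if it has at least $0.4m$ neighbours in $A_0$, and \emph{outer} otherwise. Only $o(m)$ inner vertices lie outside $A_0$. So the outer vertices induce a graph of minimum degree at least $m/4$. Let $j=o(m)$ be the number of outer vertices in $A$.

We choose a vertex $z$ and some components of $T-z$, which we call \emph{twigs}.
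\begin{enumerate}[(a)]
\item Suppose that some vertex $z$ has linear degree. The twigs are the components with between $2$ and $L$ vertices, where the constant $L$ is such that they have mass $\sigma>0$. Put $\beta=\sigma/100$.
\item Otherwise put $\beta=1/100$, and let $z$ be a lowest vertex whose subtree has more than $\beta m$ vertices. The twigs are the components below $z$ with at least two vertices.
\end{enumerate}
If $j\ge1$, then $z$ will go to $v$. In that case we \emph{export} the $j$ largest twigs, stopping early if their mass reaches $\beta/4$. They are embedded greedily among the outer vertices.

We need the following claim. Delete from $A_0$ a set of measure $\beta'\le2\beta$. Then any subtree of $T$ that contains $z$ and has mass less than $1-\beta'$ embeds in what remains, with $z$ at $v$. In case (a) we assume that it has twigs of mass at least $\sigma/2$. In case (b) we may instead put $z$ at any prescribed vertex of $A_0$.

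To prove the claim, we apply Lemma~\ref{engine} to this host and subtree, with $z$ as an anchor. After subtracting the lowest price, we may assume that it is $0$. Put $p=y^*(1/3-\beta')$ and $q=y^*(2/3-\beta')$. Then $\|y\|\ge(1/3-\beta')(p+q)$. Every vertex has a neighbour of price at most $q$, and any two have a common neighbour of price at most $p$.

Consider the two savings in the proof of Lemma~\ref{expand}, mixed with the greedy placement. They show that shrubs cost at most $(p+q)/3$ per unit mass. Shrubs at $v$ cost at most $q/2\le(p+q)/4$ per unit mass, since the larger of their two classes can be given price $0$. This settles case (a). In case (b) the roots have mass zero. If the heads have share at least $0.4$, then the cost is at most $0.6q$. Otherwise it is at most $\min\{q,0.4p\}$. Both bounds are at most $0.3(p+q)$, and the claim follows.

If the exported twigs have positive mass, then the claim completes the embedding. So suppose that exactly $j$ twigs are exported, with $k=o(m)$ vertices in total. Let $T_1$ consist of $z$ and further twigs of total mass between $\beta/2$ and $2\beta$. Let $\ell$ be the largest number of leaves at a vertex of $T_1$. If $j\ge1$, then $k-j\ge k/2\ge\ell/2$. If $j=0$ in case (b), put a vertex of $T_1$ with $\ell$ leaves at $v$, and postpone these leaves. In all other cases put $z$ at $v$.

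Embed $T_1$ outwards from $v$, leaves last, putting each vertex at a random unused neighbour in $A_0$ of the image of its parent. Each step lands in the neighbourhood of a given inner vertex with probability at least $0.04$.

The tree $T_1$ has linearly many leaves whose parent is not at $v$, or linearly many disjoint paths of three vertices of degree $2$. Call these leaves, or the centres of these paths, \emph{spare}. Call an inner vertex $u\in A$ \emph{good} if for each $x\in A_0\cup\{v\}$ there are at least $\gamma m$ spare vertices whose image is adjacent to $x$ and whose neighbours have images adjacent to $u$. Here $\gamma$ is a small constant.

In the case of paths, Azuma's inequality shows that all inner vertices of $A$ are good with high probability. In the case of leaves, apply it first to the parents, weighted by their numbers of leaves, and then to the leaves. This shows that $u$ fails with probability at most $me^{-\gamma'm}+e^{-\gamma'm/\ell}$, for a constant $\gamma'>0$. The expected number of failures is therefore $o(\ell)$. So we may assume that at most $\ell/2$ vertices fail, and that none fails in case (a).

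By the claim and the diagonal principle, we can extend the embedding in $A_0$ to a subtree that misses only $o(m)$ of the vertices still to be embedded. Add the missing vertices one at a time, apart from the postponed leaves. The exported twigs or the postponed leaves ensure that some good vertex $u$ is always unused. If the next parent is at $x$, move a suitable spare vertex to $u$, and give its old image to the new vertex. Each spare vertex is used at most once. The postponed leaves go last.
\end{proof}

\begin{lemma}\label{filltwo}
If $T$ has no giant, then (T2) does not hold.
\end{lemma}
\begin{proof}
Suppose it does. Let $T$ have $k=o(m)$ white vertices, so that at most about $k$ black vertices are not leaves. Choose disjoint sets $A_0\subseteq A$ and $B_0$, equal to $A$ and $B$ up to null sets, in which each vertex has $(2/3-o(1))m$ or more neighbours on the other side. Call a vertex other than $v$ \emph{inner} if it has at least $(|B|-0.6)m$ neighbours in $B_0$, and \emph{outer} otherwise.

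We first embed the tree without its black leaves, alternating between $A_0$ and $B_0$, and choosing each image at random among the unused neighbours. A white vertex then lands next to a given vertex of the opposite side with probability at least $1/2-o(1)$. If it goes to $B_0$, it lands next to a given inner vertex with probability at least $0.05$. The \emph{weight} of a set of white vertices is the mass of their black leaves. A set that violates Hall's condition for these leaves has weight at least $2/3$.

\smallskip\noindent{\bf Case 1:} Fewer than $k$ vertices of $A$ are outer.

Put at $v$ a white vertex with the largest number $\ell$ of leaves. Put the other white vertices in $B_0$. There are enough inner vertices in $A$ for all the black vertices. By Azuma's inequality, we may assume the following for all but at most $\ell$ of these inner vertices: each sees parents of weight at least $0.04$, and of weight at least $0.4$ if it lies in $A_0$.

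Suppose that a set $S$ of parents violates Hall's condition, with the unused inner vertices of $A$ as targets. Then $S$ does not contain the vertex at $v$. The targets missed by $S$ outnumber the leaves of the other parents, so there are more than $\ell$ of them. Hence the other parents have weight at least $0.04$. So $S$ misses a positive measure of $A_0$, and the other parents have weight at least $0.4$. But $S$ has weight at least $2/3$, a contradiction.

\smallskip\noindent{\bf Case 2:} At least $k$ vertices of $A$ are outer.

Put $z_0$ at $v$ and postpone its leaves. Let $F_1,F_2$ be the exact split, with $F_1$ the larger forest. Let $\Gamma=A_0$ if $z_0$ is white, and $\Gamma=B_0$ otherwise. Let $O$ be the set of vertices outside $B_0$ with fewer than $m/1000$ neighbours in $A_0$.

Each outer vertex has at least $(1.26-|B|)m$ neighbours in $O$, and each vertex of $O$ has at least $0.66m$ outer neighbours. So we can \emph{export} either forest, apart from its black leaves, by alternating between outer vertices and $O$. Each exported white vertex then has at least $(1.26-|\Gamma|)m$ neighbours outside $\Gamma$.

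Suppose that $|\Gamma|>2/3$. Export $F_2$, and embed $F_1$ at random as above, with its black vertices in $\Gamma$. We may assume that almost every vertex of $\Gamma$ sees at least half of the weight of $F_1$. Let $S$ violate Hall's condition.

If $S$ has more than a $0.6$ share of the weight of $F_1$, then it sees almost all of $\Gamma$. It must then include an exported parent, so it sees measure at least $1.26$. Otherwise $S$ has weight at most $0.8$ and includes parents from both forests, so it sees measure at least $2/3+0.26$. Both outcomes are absurd.

Finally suppose that $|\Gamma|=2/3$. Then $\Gamma=B_0$, and we may assume that each vertex of $A_0\cup B_0$ misses only $o(m)$ vertices on the other side. Export $F_1$, which has at most $\delta$ vertices, and add its leaves greedily, avoiding $B_0$ where possible. This uses at most $0.08m$ vertices of $B_0$ and leaves a third of $A_0$ unused. So $F_2$ embeds greedily between $A_0$ and $B_0$.
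\end{proof}

\subsection{Completing the Proof}\label{end}

Suppose that $G$ is tight. If (T1) holds, then $\Omega$ expands, so $T$ has no giant by Lemma~\ref{expand}. If (T2) holds, then $T$ has no giant by Lemma~\ref{bip}. This contradicts Lemma~\ref{fillone} or Lemma~\ref{filltwo}.

So $G$ is not tight. By Lemma~\ref{expand}, $\Omega$ does not expand. By Lemmas~\ref{nofork} and~\ref{bip}, it has a fork. By Lemma~\ref{unbalanced}, $T$ is leafy. Lemmas~\ref{leaves} and~\ref{twins} now give a scheme with no obstruction, which contradicts Lemma~\ref{engine}. This proves Theorem~\ref{main}.\hfill$\square$

\end{document}
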